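\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{maindef}[mainthm]{Definition}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\lk}{lk}
\newcommand{\id}{\mathrm{id}}
\newcommand{\DW}{\mathrm{DW}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\ZZ}{\mathbb Z}

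\title{The state sum of a fusion 2-category is a finite gauge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Douglas--Reutter state sum of every spherical prefusion 2-category is a twisted Dijkgraaf--Witten theory, possibly coupled to spin structures, with an action of finite order and an explicit Euler factor. We deduce this from a classification, in characteristic zero, of all oriented 4-dimensional topological field theories whose state space on the 3-sphere is one-dimensional.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
\renewcommand{\thesubsection}{I.\arabic{subsection}}

The state sums of Turaev--Viro and Barrett--Westbury turn a spherical fusion category into an invariant of 3-manifolds~\cite{TV,BW}. Douglas and Reutter found the corresponding construction in dimension four. Their main theorem says that a spherical prefusion 2-category $\cC$ gives an invariant $Z_\cC$ of closed oriented piecewise-linear 4-manifolds, possibly with singular vertices~\cite[Thm 3.3.13]{DR}. This invariant contains those of Crane--Yetter--Kauffman, Yetter, Mackaay, and Cui, and it has recently been extended by Cellot to manifolds equipped with a map to a target space~\cite{Cellot}. The theorem does not say what $Z_\cC$ measures.

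Two lines of later work bear on that question. On the topological side, Reutter proved that a \emph{semisimple} oriented 4-dimensional field theory is a stable diffeomorphism invariant, and noted that the state sum should be subject to this result~\cite{Reutter}. Reutter and Schommer-Pries showed that, among 4-manifolds with finite fundamental group, finite gauge theories already distinguish all stable diffeomorphism classes~\cite{RS}. On the algebraic side, Lan--Kong--Wen, Lan--Wen, and Johnson-Freyd classified $(3+1)$-dimensional topological orders, modeled by higher categories, in terms of finite groups~\cite{LKW,LW,JF}. Fusion 2-categories and their Drinfeld centers have been classified in similar terms~\cite{Decoppet,Classification}. These results predict that the state sum is a gauge theory. To our knowledge, that prediction has not been proved, either for the state sum or for semisimple field theories in general.

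In this paper we prove it, and we find that neither semisimplicity nor any higher-categorical structure needs to be assumed. Every oriented 4-dimensional Atiyah field theory whose only local operators are scalars is isomorphic to a finite gauge theory, and the state sum is such a field theory.

\subsection{Finite gauge theories}

Throughout, $k$ is an algebraically closed field of characteristic zero. Manifolds are compact and oriented, and they are smooth except where a triangulation is in use. In dimension four we pass freely between smooth and piecewise-linear manifolds, as in~\cite[Sec 3.1]{DR}. We write $\chi$ for the Euler characteristic and $\sigma$ for the signature. A \emph{field theory} is a symmetric monoidal functor from the oriented 4-dimensional bordism category to $k$-vector spaces.

For a connected 4-manifold $M$, let $\Pi(M)$ be the fundamental group of the oriented frame bundle $\Fr(M)$, and let $\zeta\in\Pi(M)$ be the class of the nontrivial loop in a fiber. Let $G$ be a finite group and let $z\in G$ be central with $z^2=1$. Write $\Hom_z(\Pi(M),G)$ for the set of homomorphisms taking $\zeta$ to $z$. Such a homomorphism gives a lift of the structure group of $M$ to $(\mathrm{Spin}(4)\times G)/\langle(-1,z)\rangle$, which we call a \emph{$(G,z)$-structure}. For $z=1$ this is a principal $G$-bundle, and for $G=\langle z\rangle\cong\ZZ/2$ it is a spin structure. Let $\Omega_4(G,z)$ be the bordism group of 4-manifolds with a $(G,z)$-structure.

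\begin{maindef}
For $\lambda\in k^\times$ and a character $\alpha\colon\Omega_4(G,z)\to k^\times$, the \emph{gauge invariant} of a closed connected 4-manifold is
\[
\DW_{\lambda,G,z,\alpha}(M):=\frac{\lambda^{\chi(M)}}{|G|}\sum_{\rho\in\Hom_z(\Pi(M),G)}\alpha(M,\rho).
\]
\end{maindef}

\noindent This is the partition function of a field theory, also denoted $\DW_{\lambda,G,z,\alpha}$, which is due in this generality to Reutter and Schommer-Pries~\cite{RS}; see Section~\ref{sec:gauge}. When $z=1$ it is a Dijkgraaf--Witten theory~\cite{DW} multiplied by exponentials of $\chi$ and $\sigma$.

\subsection{The state sum in closed form}

The \emph{exterior} of a singular 4-manifold is the complement of open cone neighborhoods of its singular points.

\begin{mainthm}\label{thm:A}
Let $\cC$ be a spherical prefusion 2-category. There are a finite group $G$, a central element $z\in G$ with $z^2=1$, a square root $\lambda$ of $|G|/\dim(\cC)$, and a character $\alpha$ of $\Omega_4(G,z)$ of finite order, with the following properties.
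\begin{enumerate}
\item For every closed connected 4-manifold $M$,
\[
Z_\cC(M)=\frac{\lambda^{\chi(M)}}{|G|}\sum_{\rho\in\Hom_z(\Pi(M),G)}\alpha(M,\rho).
\]
\item The state sum extends to a field theory, and this field theory is isomorphic to $\DW:=\DW_{\lambda,G,z,\alpha}$.
\item There are linear functionals $b_Y\colon\DW(Y)\to k$, one for each closed 3-manifold $Y$, such that a singular 4-manifold $K$ with exterior $W$ and singular links $Y_1,\dots,Y_r$ satisfies
\[
Z_\cC(K)=(b_{Y_1}\otimes\dots\otimes b_{Y_r})\big(\DW(W)\big).
\]
\end{enumerate}
\end{mainthm}

\noindent This is proved in Section~\ref{sec:conclusion}. On a nonsingular manifold, then, the state sum is an Euler factor times a sum of roots of unity, indexed by homomorphisms to one finite group. Any further information in $\cC$ can enter only at singular points. The finiteness of the order of $\alpha$ is an analogue of the Anderson--Moore--Vafa theorem on central charges~\cite{AM,Vafa}, and its proof makes essential use of singular manifolds.

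\subsection{Field theories without local operators}

\begin{maindef}
A field theory $Z$ is \emph{simple} if $Z(S^3)$ is one-dimensional.
\end{maindef}

\begin{mainthm}\label{thm:B}
The simple field theories are, up to monoidal natural isomorphism, exactly the gauge theories $\DW_{\lambda,G,z,\alpha}$.
\end{mainthm}

\noindent This appears as Theorem~\ref{thm:classification}. Reutter calls a field theory semisimple when both of the commutative algebras $Z(S^3)$ and $Z(S^2\times S^1)$ are semisimple. Theorem~\ref{thm:B} classifies all such theories, and it makes the second condition superfluous.

\begin{maincor}\label{cor:C}
Let $Z$ be a field theory such that the algebra $Z(S^3)$ is semisimple, for instance the state sum of a spherical prefusion 2-category. Let $M$ be a closed connected smooth 4-manifold.
\begin{enumerate}
\item The number $Z(M)$ depends only on the oriented homeomorphism type of $M$.
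\item If $\pi_1(M)$ has no nontrivial finite quotient, then $Z(M)$ depends only on $\chi(M)$, on $\sigma(M)$, and on whether $M$ is spin.
\end{enumerate}
\end{maincor}

\noindent This is also proved in Section~\ref{sec:conclusion}. The first statement removes the hypothesis on $Z(S^2\times S^1)$ from~\cite[Cor B]{Reutter}. The second shows that no such theory distinguishes $S^4$ from a homology 4-sphere whose fundamental group is Higman's group; a statement of this kind was known for gauge theories~\cite{RS}. Orientations matter here, since there are unoriented gauge theories and state sums that do detect smooth structure~\cite{RS,Hohn}.

Three questions remain open. We do not treat field theories for which $Z(S^3)$ has nilpotent elements; these never come from the state sum. We do not compute the functionals $b_Y$. Nor do we determine, for $z\neq 1$, which characters of finite order are realized by spherical prefusion 2-categories.

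\subsection{Overview}

\subsubsection*{Guide}
Sections~\ref{sec:lines} and~\ref{sec:classify} make no use of 2-categories. A reader willing to accept Theorem~\ref{thm:B} can go to Section~\ref{sec:statesum}, which needs from the earlier sections only Proposition~\ref{prop:partition} and the classification itself.

\subsubsection*{Outline}
Section~\ref{sec:lines} associates to a simple field theory a symmetric monoidal category of punctured 3-manifolds. Because the dimension of a state space is itself a partition function, this category has at most exponential growth. That forces it to be semisimple, by the symmetric case of a result of Etingof and Penneys~\cite{EP}, and Deligne's theorem then provides a fiber functor~\cite{Deligne}.

Section~\ref{sec:classify} shows that the punctured $S^1\times S^2$ is a commutative Hopf algebra, in analogy with the punctured torus one dimension lower~\cite{CY}. Its spectrum is the gauge group. The invariant of a 4-manifold splits into sectors indexed by holonomy, and a surgery argument of the kind used by Kreck~\cite{Kreck} shows that each sector is a bordism invariant. A second Tannakian argument recovers the theory from its partition function. McNamara and Wang have carried out a related reconstruction for unitary theories~\cite{MW}.

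Section~\ref{sec:statesum} shows that the state sum is a simple field theory, computes its Euler factor, and proves that its action has finite order.

\renewcommand{\thesubsection}{\thesection.\arabic{subsection}}

\section{Simple field theories}\label{sec:lines}

\subsection{Gauge theories are simple}\label{sec:gauge}

In any dimension $n\geq3$, a $(G,z)$-structure on $N$ may be described as a principal $G$-bundle on $\Fr(N)$ with holonomy $z$ around the fiber loop. Boundaries inherit structures by means of a normal vector. For connected $N$, the set $\Hom_z(\Pi(N),G)$ classifies structures together with a trivialization at a base frame. Since $G$ is finite, the group $\Omega_4(G,z)$ is finitely generated and the signature is a rational isomorphism on it.

\begin{recollection}[Finite path integrals {\cite{RS}}]
The invariant $\lambda^\chi\alpha$ is the partition function of an invertible field theory $L$ of $(G,z)$-manifolds, valued in super vector spaces. Summing over structures gives an oriented super field theory $\DW_{\lambda,G,z,\alpha}$, whose partition function is the gauge invariant. Its state space on $Y$ is the direct sum, over isomorphism classes of structures $s$ on $Y$, of the coinvariants of $\mathrm{Aut}(s)$ on the super line $L(Y,s)$. The construction is stated in~\cite{RS} over $\mathbb C$, but it uses only that the field is algebraically closed of characteristic zero.
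\end{recollection}

\begin{proposition}[Gauge theories are even and simple]\label{prop:exist}
The theory $\DW_{\lambda,G,z,\alpha}$ takes values in ordinary vector spaces, and it is simple.
\end{proposition}
\begin{proof}
The element $z$ is an automorphism of every structure $(Y,s)$. Its mapping torus is $Y\times S^1$ with the structure that bounds $Y\times D^2$, so $z$ has supertrace $1$ on $L(Y,s)$. Thus $z$ acts by $-1$ on every odd line, and odd lines have no coinvariants. Each of the $|G|$ based structures on $S^1\times S^3$ extends over $S^1\times D^4$. Hence the state space of $S^3$ has dimension $\DW_{\lambda,G,z,\alpha}(S^1\times S^3)=1$.
\end{proof}

\subsection{The category of punctured 3-manifolds}

From here to the end of Section~\ref{sec:classify}, fix a simple field theory $Z$. The vector $Z(D^4)$ is the unit of the one-dimensional algebra $Z(S^3)$, and the pairing on $Z(S^3)$ is nondegenerate. So $Z(S^4)\neq0$, and the cylinder on $S^3$ equals $Z(S^4)^{-1}$ times a pair of balls. In particular
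\begin{equation}\label{eq:neck}
Z(W\mathbin{\#}W')=Z(S^4)^{-1}\,Z(W)\otimes Z(W').
\end{equation}

A \emph{punctured 3-manifold} is a connected 3-manifold $P$ with an identification $\partial P=\partial D^3$. A \emph{relative bordism} $P\to Q$ is a connected 4-manifold with corners whose boundary is identified with
\[
Y(P,Q):=\overline P\cup(S^2\times[0,1])\cup Q.
\]
We call $P$ its bottom and $Q$ its top. Relative bordisms, taken up to diffeomorphism fixing the boundary, compose by stacking.

Define $P\otimes Q$ by substituting $P$ and $Q$ for two little balls in $D^3$, and define the product of relative bordisms in the same way inside $D^3\times[0,1]$. Spaces of little 3-balls are simply connected, so this is a symmetric monoidal structure, with unit $\one=D^3$. The dual of $P$ is $\overline P$, with its boundary reparametrized by a reflection. Evaluation and coevaluation are obtained by substituting $P\times[0,1]$ for a U-shaped tube in $D^3\times[0,1]$.

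\begin{construction}[The linear category of a field theory]
Allow a relative bordism $P\to Q$ to have further closed boundary components, at which vectors of $Z$ are inserted. It then has a value in $Z(Y(P,Q))$. Every vector is such a value, as one sees from the cylinder on $Y(P,Q)$. Composing or tensoring with a fixed relative bordism amounts to attaching a bordism along $Y(P,Q)$, and so acts on values by a linear map. We therefore obtain a $k$-linear rigid symmetric monoidal category with
\[
\Hom(P,Q):=Z(Y(P,Q)).
\]
Let $\cA$ be its additive and idempotent completion.
\end{construction}

\noindent We use the same symbol for a relative bordism and for its value in $\cA$. We have $\End(\one)=k$. If $M$ is closed and connected, then $M$ minus a ball is a relative bordism $\one\to\one$, equal to the scalar $Z(M)/Z(S^4)$.

\begin{lemma}[The trace pairing is nondegenerate]\label{lem:nondeg}
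For all objects $X,X'$ of $\cA$, the pairing $\Hom(X',X)\times\Hom(X,X')\to k$ given by $(g,f)\mapsto\tr(gf)$ is nondegenerate.
\end{lemma}
\begin{proof}
The property passes to direct sums and summands. By rigidity, it then suffices to treat $X=\one$ and $X'=P$. Put $Y=Y(\one,P)$. After multiplication by $Z(S^4)$, the composition $\Hom(P,\one)\times\Hom(\one,P)\to k$ is the gluing pairing $Z(\overline Y)\times Z(Y)\to k$. This is nondegenerate in every field theory.
\end{proof}

\subsection{The category is semisimple}

\begin{lemma}[Growth is at most exponential]\label{lem:growth}
For each object $X$ of $\cA$ there is a constant $C$ such that $\dim\End(X^{\otimes n})\leq C^n$ for all $n\geq1$.
\end{lemma}
\begin{proof}
We may assume that $X$ is a sum of $r$ punctured 3-manifolds. Then $\End(X^{\otimes n})$ is a sum of $r^{2n}$ spaces $Z(Y_1\#\cdots\#Y_{2n})$, where the $Y_i$ come from a finite list independent of $n$.

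Removing two balls from $Y_i$ and multiplying by $S^1$ gives an endomorphism $L_i$ of $Z(S^2\times S^1)$. Let $\eta$ and $\epsilon$ be the vector and covector defined by $D^3\times S^1$. Then
\[
\dim Z(Y_1\#\cdots\#Y_{2n})=Z\big((Y_1\#\cdots\#Y_{2n})\times S^1\big)=\epsilon L_1\cdots L_{2n}\eta .
\]
Choose a basis of $Z(S^2\times S^1)$. The entries of $\epsilon$, $\eta$, and the $L_i$ generate a finitely generated field of characteristic zero, which we embed in $\mathbb C$. The integer above is then bounded by the product of the norms of the factors.
\end{proof}

The next lemma is a special case of results in~\cite{EP}. We include the short proof available for symmetric categories.

\begin{lemma}[A criterion for semisimplicity]\label{lem:ss}
Let $\cD$ be an additive, idempotent complete, $k$-linear rigid symmetric monoidal category with $\End(\one)=k$. Suppose that its trace pairings are nondegenerate and that $\dim\End(X^{\otimes n})$ is finite and grows at most exponentially for each $X$. Then $\cD$ is a semisimple abelian category.
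\end{lemma}
\begin{proof}
For large $n$, the map $k[S_n]\to\End(X^{\otimes n})$ has a nonzero kernel. After multiplying by a permutation, we find an element $a=\sum_\pi a_\pi\pi$ of the kernel with $a_{\id}\neq0$.

Suppose that some nilpotent $f\in\End(X)$ has nonzero trace. Replacing $f$ by its highest power with nonzero trace, we may assume that $\tr(f^j)=0$ for all $j\geq2$. The trace of $\pi\circ f^{\otimes n}$ is the product of the numbers $\tr(f^j)$, as $j$ runs over the cycle lengths of $\pi$. Therefore
\[
0=\tr(a\circ f^{\otimes n})=a_{\id}\tr(f)^n,
\]
a contradiction. So nilpotent endomorphisms have trace zero.

It follows that the Jacobson radical of $\End(X)$ lies in the kernel of the trace pairing, and so vanishes. An additive idempotent complete category with finite-dimensional semisimple endomorphism algebras is semisimple abelian~\cite[Lem 2]{Jannsen}.
\end{proof}

Deligne's theorem states that a rigid symmetric abelian category over $k$, with $\End(\one)=k$ and with objects of finite length, admits a faithful exact symmetric monoidal functor to finite-dimensional super vector spaces whenever the lengths of tensor powers grow at most exponentially. See~\cite{Deligne}, and~\cite{CEO} for this formulation. In a semisimple category, the length of $X$ is at most $\dim\End(X)$. The three lemmas therefore give the following.

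\begin{corollary}[There is a fiber functor]\label{cor:fiber}
There is a faithful $k$-linear symmetric monoidal functor $F$ from $\cA$ to finite-dimensional super vector spaces.
\end{corollary}

\section{A simple field theory is a finite gauge theory}\label{sec:classify}

\subsection{Framed arcs define a Hopf algebra}

A \emph{based 4-manifold} is a relative bordism $W\colon\one\to P$ without insertions. Its base frame is the standard frame at a point of the bottom $D^3$. These frames form a contractible family, so the choice of point is immaterial.

Let $U\colon\one\to H$ be the result of attaching a 1-handle to the top of $D^3\times[0,1]$. Thus $H$ is a punctured $S^1\times S^2$. Choose $x\in\Pi(U)$ lifting a generator of $\pi_1(U)$. Put $U_n:=U^{\otimes n}$, so that
\[
\Pi(U_n)=\langle x_1,\dots,x_n\rangle\times\langle\zeta\rangle\cong F_n\times\ZZ/2,
\]
where $F_n$ is the free group. For $w\in\Pi(U_n)$ and $\gamma\in\Pi(W)^n$, let $w(\gamma)\in\Pi(W)$ be the result of substituting $\gamma_i$ for $x_i$. We use the same notation for tuples of words.

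\begin{lemma}[Tuples of loops determine factorizations]\label{lem:factor}
Let $W\colon\one\to P$ be a based 4-manifold and let $\gamma\in\Pi(W)^n$. There is a factorization $W\cong W[\gamma]\circ U_n$ under which $x_i$ maps to $\gamma_i$. The relative bordism $W[\gamma]\colon H^{\otimes n}\to P$ is unique up to diffeomorphism fixing the boundary.
\end{lemma}
\begin{proof}
A factorization is an embedding of $U_n$ in $W$ that restricts on $D^3\times[0,1]$ to a collar of the bottom. By uniqueness of collars and tubular neighborhoods, we may fix the collar and the ends of the handles. The remaining data are $n$ disjoint framed arcs with prescribed ends.

By the Smale--Hirsch theorem, regular homotopy classes of framed immersed arcs with prescribed ends correspond to homotopy classes of paths in $\Fr(W)$. Closing up through the collar identifies these with elements of $\Pi(W)$. In a 4-manifold, generic arcs are embedded and disjoint, and they remain so in generic one-parameter families. Hence $\gamma$ determines a unique isotopy class of embeddings. By isotopy extension, it determines the complement.
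\end{proof}

The uniqueness statement immediately gives the rules
\begin{equation}\label{eq:rules}
\begin{gathered}
W[\,]=W,\qquad U_n[x_1,\dots,x_n]=\id,\qquad (V\circ W)[\gamma]=V\circ W[\gamma],\\
(W\otimes W')[\gamma,\gamma']=W[\gamma]\otimes W'[\gamma'],\qquad W[w(\gamma)]=W[\gamma]\circ U_n[w].
\end{gathered}
\end{equation}
It also shows that $U_2[x_2,x_1]$ is the symmetry of $H\otimes H$. Indeed, the composite of the symmetry with $U_2$ is diffeomorphic to $U_2$ by a diffeomorphism that exchanges the two little balls through translations, and this diffeomorphism exchanges $x_1$ and $x_2$.

Consequently the assignments $F_n\mapsto H^{\otimes n}$ and $(w\colon F_m\to F_n)\mapsto U_n[w]$ define a symmetric monoidal functor to $\cA$ from finitely generated free groups, with their free product. Since $F_1$ is a cogroup, $H$ is a commutative Hopf algebra. Its product, unit, coproduct, counit, and antipode are
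\[
U_1[x,x],\qquad U_1[\,],\qquad U_2[x_1x_2],\qquad U_0[1],\qquad U_1[x^{-1}].
\]

\subsection{The gauge group is finite}

Let $T\colon\one\to\one$ be $S^1\times S^3$ minus a ball. Choose $t\in\Pi(T)$ lifting a generator of $\pi_1(T)$, and put $\int:=T[t]\colon H\to\one$.

\begin{lemma}[There is a normalizable integral]\label{lem:integral}
We have $(\id\otimes\int)\circ U_2[x_1x_2]=U_1[\,]\circ\int$. Moreover $\int\circ\,U_1[\,]=Z(S^4)^{-1}$.
\end{lemma}
\begin{proof}
By~\eqref{eq:rules}, the two sides of the first equation are $(U\otimes T)[xt]$ and $(U\otimes T)[t]$. The manifold $U\otimes T$ is obtained from $U$ by removing two balls and inserting a tube $S^3\times[0,1]$, through which $t$ passes once. Slide the first ball, with its frame, around the loop $x$ in the appropriate direction. The resulting diffeomorphism fixes both balls and the boundary, and so extends by the identity over the tube. It takes $t$ to $xt$. This proves the first equation.

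The second composite is $T=Z(S^1\times S^3)/Z(S^4)$, and $Z(S^1\times S^3)=\dim Z(S^3)=1$.
\end{proof}

\begin{proposition}[The Hopf algebra consists of functions on a finite group]\label{prop:group}
There are a finite group $G$, a central element $z\in G$ with $z^2=1$, and an isomorphism of Hopf algebras $F(H)\cong k^G$, with the following properties.
\begin{enumerate}
\item For $w\in\Pi(U_n)^m$, the map $F(U_n[w])\colon k^{G^m}\to k^{G^n}$ is pullback along the word map $w\colon G^n\to G^m$, in which $\zeta$ is evaluated at $z$.
\item The functional $F(\int)$ takes the value $c:=(|G|\,Z(S^4))^{-1}$ on each delta function $\delta_g$.
\end{enumerate}
\end{proposition}
\begin{proof}
The dual $F(H)^*$ is a finite-dimensional supercocommutative Hopf superalgebra. By the Cartier--Kostant theorem~\cite[Thm 3.3]{Kostant}, it is the smash product of the group algebra of its group $G$ of grouplike elements with the enveloping algebra of its Lie superalgebra $\mathfrak g$ of primitive elements. Finite-dimensionality forces $G$ to be finite and $\mathfrak g$ to be purely odd. Thus $F(H)^*=\Lambda(\mathfrak g)\rtimes k[G]$.

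Write $F(\int)=\sum_g u_g\,g$ with $u_g\in\Lambda(\mathfrak g)$. Lemma~\ref{lem:integral} says that $\phi\cdot F(\int)=\phi(1)F(\int)$ for all $\phi\in F(H)^*$. If $\mathfrak g$ contained an element $v\neq0$, then $vu_g=0$ for all $g$, so no $u_g$ would have a constant term. That would give $F(\int)(1)=0$, contrary to the lemma. Hence $\mathfrak g=0$ and $F(H)=k^G$. Invariance under $G$ and the value $F(\int)(1)=Z(S^4)^{-1}$ now give (2).

Statement (1) holds for words not involving $\zeta$, because such maps are built from the Hopf structure. By~\eqref{eq:rules}, $U_0[\zeta]\colon H\to\one$ is an algebra homomorphism, so $F(U_0[\zeta])$ is evaluation at some $z\in G$. For a general $w$, let $\tilde w$ be a tuple of words in $F_{n+1}$ obtained by writing $x_{n+1}$ in place of $\zeta$. Then $U_n[w]=(\id\otimes U_0[\zeta])\circ U_{n+1}[\tilde w]$, which proves (1). Finally, the equations $U_1[x\zeta]=U_1[\zeta x]$ and $U_0[\zeta^2]=U_0[1]$ show that $z$ is central and that $z^2=1$.
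\end{proof}

\subsection{The sectors are bordism invariants}

\begin{lemma}[Decomposition by holonomy]\label{lem:sectors}
Let $W\colon\one\to P$ be a based 4-manifold. There are unique vectors $F(W,\rho)\in F(P)$, indexed by $\rho\in\Hom_z(\Pi(W),G)$, such that
\[
F(W[\gamma])(\delta_g)=\sum_{\rho\,:\,\rho(\gamma)=g}F(W,\rho)
\]
for all $n\geq 0$, $\gamma\in\Pi(W)^n$, and $g\in G^n$. In particular $F(W)=\sum_\rho F(W,\rho)$. Moreover,
\[
F(W\otimes W',\rho)=F(W,\rho|_W)\otimes F(W',\rho|_{W'}).
\]
\end{lemma}
\begin{proof}
Put $m(\gamma,g):=F(W[\gamma])(\delta_g)$. By~\eqref{eq:rules} and Proposition~\ref{prop:group},
\begin{equation}\label{eq:push}
m(w(\gamma),h)=\sum_{g\,:\,w(g)=h}m(\gamma,g).
\end{equation}
Choose $\gamma$ generating $\Pi(W)$, and let $w$ be a single word with $w(\gamma)=1$. Apply~\eqref{eq:push} to the two tuples $(x_1,\dots,x_n,w)$ and $(x_1,\dots,x_n,1)$, with $h=(g,w(g))$. The left sides agree. The first right side is $m(\gamma,g)$, and the second is zero unless $w(g)=1$.

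So $m(\gamma,g)$ vanishes unless $g=\rho(\gamma)$ for some $\rho\in\Hom_z(\Pi(W),G)$. We are forced to set $F(W,\rho):=m(\gamma,\rho(\gamma))$. Every other tuple has the form $w(\gamma)$, so~\eqref{eq:push} gives the stated formula. For the product formula, use a generating tuple of $\Pi(W\otimes W')$ obtained by joining generating tuples for the two factors.
\end{proof}

The core circle of $U$ has two framings. Choose the one for which $x$ becomes trivial in the group $\Pi$ of the trace of the surgery. Let $E\colon\one\to H$ be the result of that surgery, and let $e\in k$ be the value of the function $F(E)\in k^G$ at the identity of $G$.

\begin{lemma}[Surgery rescales a sector]\label{lem:surgery}
Let $(W',\rho')$ be obtained from $(W,\rho)$ by an interior surgery whose trace carries a $(G,z)$-structure extending both.
\begin{enumerate}
\item For surgery on a 0-sphere, $F(W',\rho')=c\,F(W,\rho)$.
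\item For surgery on a circle, $F(W',\rho')=e\,F(W,\rho)$.
\end{enumerate}
Moreover $ce=1$.
\end{lemma}
\begin{proof}
In the first case $W'\cong W\otimes T$. Every sector of $T$ equals $c$, by Proposition~\ref{prop:group}(2), so the product formula applies.

In the second case, join the framed circle to the bottom of $W$ by an arc. This gives a factorization $W\cong W[\gamma_0]\circ U$ that takes the framed core of $U$ to the given framed circle. Thus $W'\cong W[\gamma_0]\circ E$. Since $\gamma_0$ is trivial in the trace, $\rho(\gamma_0)=1$.

Choose a generating tuple $\gamma$ of $\Pi(W)$, represented by arcs in the complement of $U$. By general position, removing a circle from $W$ does not change $\Pi$, and removing a 2-sphere from $W'$ induces a surjection on $\Pi$. So $\gamma$ also generates $\Pi(W')$. We have $\rho'(\gamma)=\rho(\gamma)$ and $W'[\gamma]=W[\gamma_0,\gamma]\circ(E\otimes\id)$. Lemma~\ref{lem:sectors} therefore gives
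\[
F(W',\rho')=\sum_{h\in G}F(E)(h)\;F(W[\gamma_0,\gamma])(\delta_h\otimes\delta_{\rho(\gamma)})=F(E)(\rho(\gamma_0))\,F(W,\rho)=e\,F(W,\rho).
\]

Finally, apply this to $W=T$, with $\gamma_0=t$ and $\rho(t)=1$. The result of the surgery is a 4-ball, whose only sector equals $1$. Hence $ec=1$.
\end{proof}

Choose $\lambda\in k^\times$ with
\begin{equation}\label{eq:lambda}
\lambda^2=e=|G|\,Z(S^4),
\end{equation}
and put $\widehat F(W,\rho):=\lambda^{1-\chi(W)}F(W,\rho)$. These normalized sectors are still multiplicative under $\otimes$. The two surgeries change $\chi$ by $-2$ and $+2$ respectively, so $\widehat F$ is invariant under both.

\begin{lemma}[Normalized sectors are bordism invariants]\label{lem:bordism}
If $(W,\rho)$ and $(W',\rho')$ are based 4-manifolds that are $(G,z)$-bordant relative to their common boundary, then $\widehat F(W,\rho)=\widehat F(W',\rho')$.
\end{lemma}
\begin{proof}
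We may take the bordism to be connected. It then has a handle decomposition relative to $W$ with handles of indices $1,2,3,4$, attached in that order. Consider the level between the 2-handles and the 3-handles. It is obtained from $W$ by surgeries on 0-spheres and circles. Turning the bordism upside down, it is obtained from $W'$ in the same way. All of these surgeries carry structures, so Lemma~\ref{lem:surgery} applies to each.
\end{proof}

\begin{proposition}[The partition function is a gauge invariant]\label{prop:partition}
There is a character $\alpha\colon\Omega_4(G,z)\to k^\times$ such that $Z(M)=\DW_{\lambda,G,z,\alpha}(M)$ for all closed $M$. If $(W,\rho)$ and $(W',\rho')$ have the same based boundary and induce the same based structure on it, then
\begin{equation}\label{eq:relative}
\widehat F(W,\rho)=\alpha(W\cup\overline{W'},\rho\cup\rho')\,\widehat F(W',\rho').
\end{equation}
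\end{proposition}
\begin{proof}
For closed connected $M$, let $M^\circ\colon\one\to\one$ be $M$ minus a ball, and put $\alpha(M,\rho):=\widehat F(M^\circ,\rho)\in k$.

Suppose that $(M,\rho)$ and $(M',\rho')$ are bordant. Choose a connected bordism, and take connected sums with copies of $S^1\times S^4$ until its holonomy is onto $G$. There is then a framed arc between the two base frames along which parallel transport matches the two trivializations. Deleting a neighborhood of this arc gives a bordism relative to the boundary from $(M^\circ,\rho)$ to $(M'^\circ,\rho')$. By Lemma~\ref{lem:bordism}, $\alpha$ depends only on the bordism class.

Every class has a connected representative, and addition is represented by connected sum. Since $\widehat F$ is multiplicative and $\alpha(S^4)=1$, the function $\alpha$ is a character. By Lemma~\ref{lem:sectors} and~\eqref{eq:lambda},
\[
Z(M)=Z(S^4)\sum_\rho\lambda^{\chi(M)-2}\alpha(M,\rho)=\frac{\lambda^{\chi(M)}}{|G|}\sum_\rho\alpha(M,\rho).
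\]

For~\eqref{eq:relative}, let $X=W\cup\overline{W'}$. The closed structured manifold $W\cup\overline{W'\#X}$ represents $[X]-[X]=0$. So $W$ is bordant to $W'\otimes X^\circ$ relative to the boundary, and we apply Lemma~\ref{lem:bordism} again.
\end{proof}

\subsection{The partition function determines the theory}

Let $Y$ be a closed 3-manifold. A formal linear combination $\sum_i a_iW_i$ of 4-manifolds with boundary $Y$ is \emph{null} if $\sum_i a_iZ(W_i\cup\overline V)=0$ for every $V$ with boundary $Y$. This condition involves only the partition function.

\begin{lemma}[Null combinations vanish]\label{lem:null}
If $\sum_i a_iW_i$ is null, then $\sum_i a_iZ(W_i)=0$ in $Z(Y)$.
\end{lemma}
\begin{proof}
The case $Y=\emptyset$ is clear, and closed components of the $W_i$ can be absorbed into the coefficients. Suppose that $Y$ has $r$ components. Let $B$ be the bordism that joins them by $r-1$ one-handles. The double $\overline B\circ B$ is obtained from $Y\times[0,1]$ by $r-1$ connected sums among its components. By~\eqref{eq:neck} it is a nonzero multiple of the identity, so $Z(B)$ is injective. The combination $\sum_i a_i\,B\circ W_i$ is again null. We may therefore assume that $Y$ and all the $W_i$ are connected, and regard the $W_i$ as based.

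The signature has finite kernel on $\Omega_4(G,z)$. So we may write $\alpha=q^\sigma\alpha_0$, where $q\in k^\times$ and $\alpha_0$ has finite order. Let $S$ be the finite set of based structures on $Y$ that extend over some connected 4-manifold. For each $s\in S$ choose an extension $(W_s,\rho_s)$. For a connected $W$ with boundary $Y$, define a vector $p(W)\in k^S$ by
\[
p_s(W):=\sum_{\rho\,:\,\rho|_Y=s}\alpha_0(W\cup\overline{W_s},\rho\cup\rho_s).
\]
Its entries lie in a cyclotomic subfield of $k$, on which we denote complex conjugation by a bar. Proposition~\ref{prop:partition}, van Kampen's theorem, and additivity of the signature give
\begin{align*}
F(W)&=\lambda^{\chi(W)-1}q^{\sigma(W)}\sum_s p_s(W)\,q^{-\sigma(W_s)}\widehat F(W_s,\rho_s),\\
Z(W\cup\overline V)&=|G|^{-1}\lambda^{\chi(W)+\chi(V)}q^{\sigma(W)-\sigma(V)}\sum_s p_s(W)\,\overline{p_s(V)}.
\end{align*}

Put $u:=\sum_i a_i\lambda^{\chi(W_i)}q^{\sigma(W_i)}p(W_i)$. By the second formula, nullity says that $\sum_s u_s\overline{p_s(V)}=0$ for all connected $V$. Choose $V_1,\dots,V_m$ such that the $p(V_j)$ form a basis of the span of all the vectors $p(W)$. The matrix with entries $\sum_s p_s(V_i)\overline{p_s(V_j)}$ is the Gram matrix of linearly independent vectors over a cyclotomic field. It is therefore positive definite, and in particular invertible. Since $u$ lies in the span, $u=0$.

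The first formula now gives $\sum_i a_iF(W_i)=0$, and $F$ is faithful.
\end{proof}

\begin{proposition}[Simple theories are determined by closed manifolds]\label{prop:rigid}
Two simple field theories with the same partition function are monoidally isomorphic.
\end{proposition}
\begin{proof}
Linearize the bordism category, divide by the tensor ideal of null combinations, and let $\cD$ be the additive and idempotent completion. This category depends only on the partition function. It has $\End(\one)=k$, and its trace pairings are nondegenerate by construction.

By Lemma~\ref{lem:null}, both theories descend to symmetric monoidal functors from $\cD$ to finite-dimensional vector spaces. Both functors are faithful, because any combination annihilated by a field theory is null. In particular $\cD$ has at most exponential growth, and so is semisimple by Lemma~\ref{lem:ss}. Thus the two theories are fiber functors on a Tannakian category.

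There are countably many closed 3-manifolds, so $\cD$ is the union of an increasing sequence of finitely generated Tannakian subcategories. On each of these, the monoidal isomorphisms between the two fiber functors form a torsor under an affine group scheme of finite type~\cite[Thm 3.2 and Prop 2.20]{DM}. The restriction maps between successive torsors are faithfully flat~\cite[Prop 2.21]{DM}. As $k$ is algebraically closed, each torsor has a $k$-point and each restriction map is surjective on $k$-points. A compatible sequence of points is the required isomorphism.
\end{proof}

\begin{theorem}[Classification of simple field theories]\label{thm:classification}
Every theory $\DW_{\lambda,G,z,\alpha}$ is a simple field theory, and every simple field theory is isomorphic to one of these.
\end{theorem}
\begin{proof}
Combine Propositions~\ref{prop:exist}, \ref{prop:partition}, and~\ref{prop:rigid}.
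\end{proof}

\begin{remark}[Recovering the parameters]\label{rem:order}
The manifolds $S^4$ and $S^2\times S^2$ each carry a single based structure, and that structure bounds. Hence
\[
Z(S^4)=\lambda^2/|G|,\qquad Z(S^2\times S^2)=\lambda^4/|G|,\qquad |G|=Z(S^2\times S^2)/Z(S^4)^2 .
\]
The sign of $\lambda$ is a matter of choice, since $(\lambda,\alpha)$ and $(-\lambda,(-1)^\sigma\alpha)$ define the same invariant. For the uniqueness of the remaining data, see~\cite{RS}.
\end{remark}

\section{The state sum is a finite gauge theory}\label{sec:statesum}

\subsection{The state sum is a field theory}\label{sec:tqft}

Fix a spherical prefusion 2-category $\cC$, with unit object $I$ and monoidal product $\square$. Put $D:=\dim(\cC)$.

We recall the notation of~\cite[Secs 3.3 and 4.3]{DR}. In an ordered triangulation, an edge $ij$ is labeled by a simple object $[ij]$, and a triangle $ijl$ is labeled by a simple 1-morphism $[ijl]\colon[ij]\,\square\,[jl]\to[il]$. Labels are taken from a fixed finite skeleton. We choose the skeleton to contain $I$, and to contain the identity 1-morphisms $I\,\square\,A\to A$ and $A\,\square\,I\to A$ for each of its objects $A$.

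A labeled tetrahedron $\kappa$ has an associator space
\[
V^+(\kappa)=\Hom\big([023]\circ([012]\,\square\,1),\ [013]\circ(1\,\square\,[123])\big),
\]
with dual space $V^-(\kappa)$. A labeled oriented 4-simplex has a 10j symbol, which is a tensor with one index for each of its five faces. A vertex has weight $D^{-1}$. An edge labeled $A$ has weight $d(A)^{-1}$, where $d(A)=\dim(A)\dim(\End(A))\,n(A)$ and $n(A)$ is the number of simple objects in the component of $A$. A triangle labeled $f$ has weight $d(f)=\dim(f)$. All the weights are nonzero.

For a combinatorial 4-manifold $K$ with boundary, contract the 10j symbols along interior tetrahedra and sum over the weighted interior labels. The result is a vector $Z_\cC(K)$ in a finite-dimensional space determined by the ordered boundary. Gluing manifolds corresponds to contracting these vectors, with the weights of the common boundary inserted~\cite[Sec 4.3.1]{DR}.

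\begin{lemma}[The state sum is a relative invariant]\label{lem:relinv}
Let $K$ and $K'$ be ordered combinatorial 4-manifolds with the same ordered boundary. If they are piecewise-linearly homeomorphic relative to the boundary, then $Z_\cC(K)=Z_\cC(K')$.
\end{lemma}
\begin{proof}
First interchange two vertices of $K$ that are adjacent in the order. Nothing changes unless they span an edge $\varepsilon$. The proofs of~\cite[Lemmas 4.1.4, 4.1.5, 4.2.1, 4.2.4, and 4.2.5]{DR} proceed one simplex at a time, and they provide the following.
\begin{itemize}
\item[-] There is a bijection from old to new labelings, together with isomorphisms from old to new associator spaces. The effect on a simplex depends only on the labels of that simplex and its faces, and it is trivial unless the simplex contains $\varepsilon$.
\item[-] Under these identifications, each weight, copairing, and 10j symbol changes by a power of a single nonzero scalar, which depends only on the label of $\varepsilon$.
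\end{itemize}

The proof of~\cite[Lemma 4.1.5]{DR} collects the exponents into a sum of terms. There is one term for each edge, triangle, or tetrahedron $\tau$ whose first and last vertices span $\varepsilon$. The term is $\chi(\lk\tau)$ for a triangle and $\chi(\lk\tau)-2$ otherwise. It vanishes for interior $\tau$, whose link is a sphere. For $\tau$ in the boundary the link is a ball, so the term is determined by $\partial K$. The factors attached to boundary simplices, which are omitted from $Z_\cC(K)$, are also determined by $\partial K$. Consequently $Z_\cC(K)$ changes by an invertible linear map that depends only on $\partial K$ and its two orders. This map is the identity when $\varepsilon$ is not a boundary edge.

We draw two conclusions. First, $Z_\cC(K)$ depends on the order only through its restriction to the boundary. Second, the bistellar identities of~\cite[Lemmas 4.3.4--4.3.6]{DR}, which are proved there for one order of the six vertices, hold for every order. Indeed, the two sides of a move have the same boundary, and so are transformed by the same map. Since odd reorderings are allowed, both orientations are covered.

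Finally, by Casali's relative form of Pachner's theorem~\cite{Casali}, two triangulations of a piecewise-linear manifold that agree on the boundary are related by interior bistellar moves.
\end{proof}

The procedure of Turaev and Viro~\cite{TV} now applies. A triangulated cylinder on a closed 3-manifold $Y$, with the same ordered triangulation at both ends, defines an idempotent. Let $Z_\cC(Y)$ be its image. Cylinders between different ordered triangulations identify these images coherently, and bordisms induce maps between them. Using Whitehead triangulations of smooth manifolds, we obtain a field theory $Z_\cC$ whose partition function is the state sum.

For each $Y$, fix an ordered triangulation, and let $b_Y\colon Z_\cC(Y)\to k$ be the functional defined by the state sum of the cone on that triangulation. A singular 4-manifold can be triangulated as the union of its exterior $W$ with such cones. Invariance of the singular state sum~\cite[Thm 3.3.13]{DR} therefore gives
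\begin{equation}\label{eq:cones}
Z_\cC(K)=(b_{Y_1}\otimes\dots\otimes b_{Y_r})\big(Z_\cC(W)\big).
\end{equation}

\subsection{The state sum is simple}

We need one algebraic identity. Fix labels on all edges and triangles of $\Delta^4$ that do not contain the edge $13$. These are exactly the labels of the two tetrahedra $0234$ and $0124$. For each choice of the remaining labels, the 10j symbols of the two orientations of $\Delta^4$ give maps
\[
Z_+\colon V^+(0123)\otimes V^+(0134)\otimes V^+(1234)\rightleftarrows V^+(0234)\otimes V^+(0124)\colon Z_- .
\]
By~\cite[Cor 4.3.10]{DR}, they satisfy
\begin{equation}\label{eq:ortho}
\sum_{[13],[013],[123],[134]}\frac{d([024])\,d([013])\,d([123])\,d([134])}{d([13])}\;Z_+Z_-=\id .
\end{equation}
Thus the maps $Z_+$ are jointly surjective and the maps $Z_-$ are jointly injective.

\begin{proposition}[The state sum has no local operators]\label{prop:simple}
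The space $Z_\cC(S^3)$ is one-dimensional.
\end{proposition}
\begin{proof}
Fix an ordered triangulated 3-sphere $\Sigma$ and a boundary vector $v$ for it. For each labeled oriented 4-simplex, remove an interior ball, triangulate so that the new boundary is $\Sigma$, and contract the state sum with $v$. This gives a \emph{punctured symbol}, a tensor of the same type as the 10j symbol. We show that there is a scalar $r(v)$ such that every punctured symbol is $r(v)$ times the corresponding 10j symbol.

Call a labeled tetrahedron $\kappa$ \emph{admissible} if $V^+(\kappa)\neq0$. If a 4-simplex has an inadmissible face, both of its symbols vanish. Call a pair $(\kappa,\kappa')$ \emph{matched} if the face $013$ of $\kappa$ has the same labels as the face $023$ of $\kappa'$. A matched pair can be used as the faces $0234$ and $0124$ in~\eqref{eq:ortho}. For a triangle label $f\colon A\,\square\,B\to C$, let $\kappa_f$ be the tetrahedron with
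\[
[01]=I,\qquad [012]=1_A,\qquad [013]=1_C,\qquad [023]=[123]=f .
\]
It is admissible, because $V^+(\kappa_f)=\End(f)$. Every $\kappa$ is matched with $\kappa_f$, where $f$ is the label of the face $013$ of $\kappa$.

\emph{Step 1: the puncture acts on each face.} Let $\kappa$ be admissible. Take any labeled oriented 4-simplex having $\kappa$ as a face, in any position, and insert vectors at the other four faces. The 10j symbol and the punctured symbol then give two vectors. Depending on the orientation, these are vectors $u,u'\in V^+(\kappa)$ or vectors $w,w'\in V^-(\kappa)$. Applying~\eqref{eq:ortho} to the pair $(\kappa,\kappa_f)$ shows that the vectors $u$ span $V^+(\kappa)$ and that the vectors $w$ span $V^-(\kappa)$.

Glue a simplex of the first kind to one of the second kind along $\kappa$, and amalgamate their vertex orders. The result is a ball with no interior vertices, edges, or triangles. By the disc theorem and Lemma~\ref{lem:relinv}, it does not matter which of the two simplices is punctured. Hence
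\[
\langle u',w\rangle=\langle u,w'\rangle .
\]
Since both families span, there is a unique $r_\kappa\in\End(V^+(\kappa))$ with $u'=r_\kappa u$ and $w'=r_\kappa^*w$ in all cases. In other words, the punctured symbol is obtained from the 10j symbol by applying $r_\kappa$, or its transpose, at any one of the five faces.

\emph{Step 2: the action is scalar.} Let $(\kappa,\kappa')$ be a matched pair of admissible tetrahedra. By Step 1, the operators $r_\kappa\otimes1$ and $1\otimes r_{\kappa'}$ agree on the image of every $Z_+$. By joint surjectivity they are equal. So $r_\kappa$ and $r_{\kappa'}$ are one and the same scalar.

If the face $013$ of $\kappa$ is $f\colon A\,\square\,B\to C$, then $(\kappa,\kappa_f)$ and $(\kappa_f,\kappa_{1_C})$ are both matched, where $1_C\colon I\,\square\,C\to C$. Thus $r_\kappa$ depends only on the label $C$ of the edge $03$ of $\kappa$. Write it as $r_C$.

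\emph{Step 3: the scalar is constant.} Label $\Delta^4$ by $[0j]=C$ for $j\geq1$, by $[ij]=I$ for $i\geq1$, and by identities on all triangles. Its 10j symbol, evaluated on identity 2-morphisms, is $\dim(C)$, which is nonzero~\cite[Cor 2.3.12]{DR}. Applying Step 1 at the faces $0123$ and $1234$ gives $r_C=r_I$. So $r(v):=r_I$ has the required property.

A punctured 4-simplex is a cylinder from $\Sigma$ to $\partial\Delta^4$. We have shown that the image of its operator lies in the line spanned by the 10j symbol. That image contains the 10j symbol, as one sees by filling the puncture, and the 10j symbol is nonzero by Step 3. Hence the cylinder has rank one.
\end{proof}

\subsection{The Euler factor is determined by the dimension}

\begin{lemma}[The invariant of the 4-sphere]\label{lem:sphere}
We have $Z_\cC(S^4)=D^{-1}$.
\end{lemma}
\begin{proof}
Triangulate $S^4$ as $\partial\Delta^5$, and use Lemma~\ref{lem:relinv} to replace five of its six simplices by one. Then $Z_\cC(S^4)$ is the weighted sum, over labelings of $\partial\Delta^4$, of $\tr(Z_+Z_-)$. By~\eqref{eq:ortho},
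\[
Z_\cC(S^4)=D^{-5}\sum\omega\;d([024])^{-1}\dim V^+(0234)\,\dim V^+(0124).
\]
Here the sum is over the labels of the two tetrahedra, and $\omega$ is the product of the weights of their edges and triangles.

The proof of~\cite[Lemma 4.3.6]{DR} establishes the following identity. For a tetrahedron $ijlm$, the weighted sum of $\dim V^+(ijlm)$, over the labels of the three edges and three triangles containing $l$, equals $D\,d([ijm])$. Apply this to $0234$ and then to $0124$. Together with~\cite[Cor B.5]{DR}, it gives
\[
Z_\cC(S^4)=D^{-3}\sum\frac{d([014])^2}{d([01])\,d([14])\,d([04])}=D^{-2}\sum_A\frac{\dim(A)}{d(A)}=D^{-1}.
\]
The last equality is the definition of $\dim(\cC)$.
\end{proof}

\subsection{The action has finite order}

By Proposition~\ref{prop:simple}, the results of Section~\ref{sec:classify} apply to $Z_\cC$. Let $(\lambda,G,z,\alpha)$ be the resulting data.

\begin{proposition}[The character is torsion]\label{prop:torsion}
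The character $\alpha$ has finite order.
\end{proposition}
\begin{proof}
A spin structure induces a $(G,z)$-structure, and $\sigma/16$ is an isomorphism $\Omega_4^{\mathrm{Spin}}\cong\ZZ$. So there is $a\in k^\times$ such that $\alpha=a^{\sigma/16}$ on spin manifolds. The image of $\Omega_4^{\mathrm{Spin}}$ has finite index in $\Omega_4(G,z)$. It therefore suffices to show that $a$ is a root of unity.

Let $W$ be a simply connected spin 4-manifold with nonempty connected boundary, and put
\[
f(W):=\lambda^{-\chi(W)}Z_\cC\big(W\cup\mathrm{cone}(\partial W)\big).
\]
We have $\Pi(W)=\langle\zeta\rangle\cong\ZZ/2$, so $W$ has exactly one sector. If $W$ and $W'$ have the same spin boundary, then~\eqref{eq:relative}, \eqref{eq:cones}, and the faithfulness of $F$ give
\begin{equation}\label{eq:anomaly}
f(W)=a^{(\sigma(W)-\sigma(W'))/16}f(W').
\end{equation}

Fix a spin handlebody $N$ of genus four. Let $\Gamma$ be the finite-index subgroup of the mapping class group of $\partial N$ that preserves the induced spin structure. Consider pairs $(\phi,W)$, where $\phi\in\Gamma$ and $W$ is a simply connected spin 4-manifold with spin boundary $N\cup_\phi\overline N$. Identify two pairs if they have the same $\phi$ and the same signature. Such a $W$ exists for every $\phi$, since $\Omega_3^{\mathrm{Spin}}=0$, and the possible signatures form a coset of $16\ZZ$.

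Gluing 4-manifolds along $N$ makes these classes into a central extension $\widetilde\Gamma$ of $\Gamma$ by $16\ZZ$. By Wall's nonadditivity theorem~\cite{Wall}, it is a finite-index subgroup of Walker's extension of the mapping class group, which is defined by the Maslov cocycle. In genus four, the class of Walker's extension is four times a generator of $H^2\cong\ZZ$; see~\cite{GM}. By transfer, its restriction to $\Gamma$ is rationally nonzero. It follows that every homomorphism $\widetilde\Gamma\to\mathbb Q$ vanishes on the generator $\theta$ of the kernel $16\ZZ$. So $\theta$ has finite order in the abelianization of $\widetilde\Gamma$.

By~\eqref{eq:anomaly}, $f$ is a function on $\widetilde\Gamma$ satisfying $f(g\theta)=af(g)$. It is not identically zero. Indeed, all spin structures on a handlebody are related by twists along meridian discs, so some $\phi\in\Gamma$ gives a Heegaard splitting of $S^3$, and $f(D^4)=\lambda^{-1}Z_\cC(S^4)\neq0$.

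We claim that the matrix $(f(gh))_{g,h\in\widetilde\Gamma}$ has finite rank. Let $W$ and $W'$ represent $g$ and $h$. The singular manifold associated to $W\cup_NW'$ is a union of two pieces. Each piece consists of one of $W$ and $W'$, together with the cone on its remaining handlebody. The two pieces meet along $J:=N\cup\mathrm{cone}(\partial N)$.

Fix an ordered triangulation of $J$ once and for all. Extend it over each piece so that $J$ is a full subcomplex and its vertices come first in the order. The state sum is then a sum, over the finitely many labels and basis vectors on $J$, of a factor depending only on $W$ times a factor depending only on $W'$. The Euler factor splits in the same way, because $\chi(W\cup_NW')=\chi(W)+\chi(W')-\chi(N)$. This proves the claim.

The right translates of $f$ therefore span a representation of $\widetilde\Gamma$ of some finite dimension $n>0$, on which $\theta$ acts by $a$. The determinant is a character of $\widetilde\Gamma$ that takes the value $a^n$ on $\theta$. Hence $a^n$ is a root of unity.
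\end{proof}

\subsection{The closed formula and its consequences}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Section~\ref{sec:tqft} and Proposition~\ref{prop:simple}, the state sum is a simple field theory. Theorem~\ref{thm:classification} gives (1) and (2). Transporting the cone functionals along the isomorphism in (2), equation~\eqref{eq:cones} gives (3). Equation~\eqref{eq:lambda} and Lemma~\ref{lem:sphere} give $\lambda^2=|G|/\dim(\cC)$. Proposition~\ref{prop:torsion} shows that $\alpha$ has finite order.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
A field theory for which $Z(S^3)$ is semisimple is a finite direct sum of simple ones~\cite{Sawin}, and on connected manifolds the partition functions of the summands add. So we may assume that $Z=\DW_{\lambda,G,z,\alpha}$.

By~\eqref{eq:neck} and Remark~\ref{rem:order}, connected sum with $S^2\times S^2$ multiplies $Z(M)$ by the nonzero scalar $\lambda^2$. By Gompf's theorem~\cite{Gompf}, closed smooth oriented 4-manifolds that are homeomorphic, preserving orientation, become diffeomorphic after finitely many such sums. This proves (1).

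Now suppose that $\pi_1(M)$ has no nontrivial finite quotient. Every $\rho\in\Hom_z(\Pi(M),G)$ induces the trivial map $\pi_1(M)\to G/\langle z\rangle$, and so has image in $\langle z\rangle$. If $z=1$, there is exactly one $\rho$, and its class comes from $\Omega_4^{\mathrm{SO}}$. If $z\neq1$, the homomorphisms $\rho$ are the spin structures on $M$. There is at most one of these, since $H^1(M;\ZZ/2)=0$, and its class comes from $\Omega_4^{\mathrm{Spin}}$. The signature is injective on both bordism groups, which proves (2).
\end{proof}

\begin{remark}[Ribbon categories]
For the delooping of a ribbon fusion category $B$, the state sum is the Crane--Yetter--Kauffman invariant and $\dim(\cC)=\dim(B)^{-1}$. In this case Reutter computed that $Z(S^2\times S^2)/Z(S^4)^2$ is the dimension of the symmetric center of $B$~\cite{Reutter}. By Remark~\ref{rem:order}, that dimension is $|G|$. When $B$ is modular, the group $G$ is trivial, and Theorem~\ref{thm:A} reduces to the familiar formula $Z_\cC(M)=\dim(B)^{\chi(M)/2}q^{\sigma(M)}$, with $q$ a root of unity.
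\end{remark}

\end{document}
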